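\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{teo}{Theorem}[section]
\newtheorem{pro}[teo]{Proposition}
\newtheorem{coro}[teo]{Corollary}
\newtheorem{lem}[teo]{Lemma}

\theoremstyle{definition}
\newtheorem{defi}[teo]{Definition}
\newtheorem{exam}[teo]{Example}
\newtheorem{rem}[teo]{Remark}

\newcommand{\V}{\mathbf V}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\m}{\mathfrak m}
\newcommand{\Ox}{\mathcal O}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}

\title{Nash blowups do not resolve isolated hypersurface singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Semple and Nash asked whether every complex algebraic variety becomes non-singular after finitely
many Nash blowups. We show that the answer is negative for isolated hypersurface singularities in
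every dimension $d\geq2$, and we give an explicit surface in $\C^3$ for which the process never
ends. We also prove that, up to a smooth factor, every normal singularity appears on the normalized
Nash blowup of an isolated hypersurface singularity. It follows that normalized Nash blowups also
fail for this class, in every dimension $d\geq9$.
\end{abstract}

\section*{Introduction}

The aim of this note is to construct isolated hypersurface singularities that survive any number
of Nash blowups. Let us recall the construction (see \cite{Se}, \cite{No}).

Let $X\subset\C^N$ be an irreducible variety of dimension $d$, with non-singular locus $X_{reg}$.
Its \textit{Nash blowup} $X^{(1)}$ is the closure in $X\times Gr(d,\C^N)$ of the set
$$\{(p,T_pX)\mid p\in X_{reg}\}.$$
The projection $X^{(1)}\to X$ is proper, is an isomorphism over $X_{reg}$, and does not depend on
the embedding. Hence the construction globalizes, and we can set $X^{(0)}=X$ and
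$X^{(n+1)}=(X^{(n)})^{(1)}$. The normalization of $X^{(1)}$ is called the \textit{normalized Nash
blowup}. The question of Semple and Nash is whether $X^{(n)}$ is non-singular for large $n$. The
same question is asked for the normalized version.

A. Nobile gave a positive answer for curves \cite{No}. After work of G. Gonz\'alez-Sprinberg
\cite{GS1}, \cite{GS2} and H. Hironaka \cite{Hi}, M. Spivakovsky proved that normalized Nash blowups
resolve every surface \cite{Sp}. Without normalization there are positive results for some families
of toric surfaces (see \cite{Re}, \cite{GM}, \cite{Du1}). The first counterexamples are due to
F. Castillo, D. Duarte, M. Leyton-\'Alvarez and A. Liendo, for both questions in dimension at least
four \cite{CDLL1}, and then for the non-normalized question in dimension three \cite{CDLL2}. More
examples appear in \cite{CDLL3} and \cite{LPR}, and the history is told in \cite{Du2}. All of these
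examples are toric. Some of those in \cite{CDLL3} are hypersurfaces, but a toric hypersurface of
dimension at least four has no isolated singular point. These papers do not settle the case of
surfaces, nor that of isolated hypersurface singularities.

We will prove that the surface $X\subset\C^3$ given by
$$(z^2-x^{41}-x^{124}y^7)^2-4x^{165}y^7+x^{2500}+y^{2500}=0$$
has an isolated singularity at the origin, and that every $X^{(n)}$ has a singular point over it.
There are similar examples in each dimension $d\geq2$. By Nobile's result this range of dimensions
is optimal. In particular, the normalizations in Spivakovsky's theorem cannot be omitted, even for a
normal surface singularity in $\C^3$.

In Section 1 we describe the charts of $X^{(n)}$ by means of successive partial derivatives.
In Section 2 we give a toric surface that is a chart of its own 29th Nash blowup, together with
hypersurfaces that lead to it. The strategy of looking for a toric variety that reappears as a chart
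is that of \cite{CDLL1}. Our hypersurfaces have non-isolated singularities, and Section 3 shows how
to make them isolated without losing a given germ in the sequence of blowups.

The last section contains the main results. The first is theorem \ref{t. main}, described above.
The second is theorem \ref{t. universal}, which says that normalized Nash blowups of isolated
hypersurface singularities contain all normal singularities, up to smooth factors. Combined with
\cite{CDLL1}, it gives a negative answer to the normalized question for isolated hypersurface
singularities of dimension at least nine.


\section{Charts of the Nash blowup}

We work over $\C$. Varieties are irreducible and germs are analytic. We first compute two
successive charts in an example that will be needed later.

\begin{exam}\label{e. first}
The surface $z^2=xt^3$ has coordinate ring $\C[x,xs^2,x^2s^3]$, where $t=xs^2$ and $z=x^2s^3$.
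A tangent plane that projects isomorphically onto the $(x,t)$-plane is determined by its slopes
$$\frac{\partial z}{\partial t}=\frac32\,xs,\qquad \frac{\partial z}{\partial x}=\frac12\,xs^3.$$
Adjoining them gives the chart $\C[x,xs,xs^2,xs^3]$ of the Nash blowup. Now take $x$ and $xs$ as
independent variables and adjoin all partial derivatives again. Since
$\partial(xs^2)/\partial(xs)=2s$, we get the chart $\C[x,s]$ of the second Nash blowup.
\end{exam}

\begin{defi}
Let $R$ be a finitely generated $\C$-domain of dimension $d$, and let $f=(f_1,\ldots,f_d)$ be
algebraically independent elements of $R$. They determine derivations $\partial/\partial f_i$ of the
field of fractions of $R$. We define
$$N_f(R)=R\Big[\frac{\partial g}{\partial f_i}\ \Big|\ g\in R,\ 1\leq i\leq d\Big].$$
\end{defi}

By the Leibniz rule, it is enough to let $g$ run over generators of $R$.

\begin{lem}\label{l. chart}
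$\Spec N_f(R)$ is an open subset of the Nash blowup of $\Spec R$.
\end{lem}
\begin{proof}
Embed $\Spec R$ using generators $f_1,\ldots,f_d,g_1,\ldots,g_r$. The $d$-planes that project
isomorphically onto the first $d$ coordinates form an open subset $\C^{rd}$ of the Grassmannian. The
coordinates of a general tangent space in this subset are the $\partial g_j/\partial f_i$. Therefore
the closure of the graph in $\Spec R\times\C^{rd}$ has coordinate ring $N_f(R)$.
\end{proof}

The Nash blowup is defined in the same way for reduced analytic spaces of pure dimension. It is
local, and it agrees with the algebraic construction on varieties (see \cite{No}).

\begin{defi}
A point $o\in X$ is \textit{persistent} if, for every $n\geq0$, the space $X^{(n)}$ has a singular
point lying over $o$.
\end{defi}

\begin{lem}\label{l. persistent}
Let $X$ and $Y$ be reduced and of pure dimension $d$.
\begin{itemize}
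\item[(i)] The image in $X$ of a persistent point of $X^{(k)}$ is persistent.
\item[(ii)] If $o\in Y$ is persistent, so is every point of $\{o\}\times\C^r$ in $Y\times\C^r$.
\item[(iii)] If $o\in Y$ is persistent and there is a closed embedding of germs
$(Y,o)\hookrightarrow(X,o')$, then $o'$ is persistent.
\end{itemize}
\end{lem}
\begin{proof}
(i) holds because the Nash blowup does not modify non-singular points, and (ii) because
$(Y\times\C^r)^{(1)}=Y^{(1)}\times\C^r$. For (iii), choose representatives such that $Y$ is a union
of irreducible components of $X$. Then $Y\cap X_{reg}$ is dense in $Y$, and $X$ and $Y$ have the same
tangent spaces there. Thus $Y^{(1)}$ is a closed analytic subset of $X^{(1)}$, and by induction
$Y^{(n)}\subset X^{(n)}$ for all $n$. A non-singular germ has no proper analytic subgerm of its own
dimension. Hence every singular point of $Y^{(n)}$ is a singular point of $X^{(n)}$.
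\end{proof}


\section{A periodic sequence of Nash blowups}

In this section we find a toric surface that reproduces itself, and we show that it is reached from
a hypersurface.

\subsection{Semigroups}

For $m=(i,j)\in\Z^2$ we write $\chi^m=u^iv^j$. Semigroups contain $0$, and $\langle\,\cdot\,\rangle$
denotes the semigroup generated by a set. Let $a,b\in\Z^2$ be linearly independent. If
$m=\lambda a+\mu b$ with $\lambda,\mu\in\Q$, then in the variables $\chi^a,\chi^b$ we have
\begin{equation}\label{e. monomials}
\frac{\partial\chi^m}{\partial\chi^a}=\lambda\chi^{m-a},\qquad
\frac{\partial\chi^m}{\partial\chi^b}=\mu\chi^{m-b}.
\end{equation}
Accordingly, we call $m-a$ an \textit{admissible difference} of $m$ if $m\notin\Q b$, and we call
$m-b$ an admissible difference of $m$ if $m\notin\Q a$. For a semigroup $S\subset\Z^2$ containing $a$
and $b$, let $S_{a,b}$ be the semigroup generated by $a$, $b$ and the admissible differences of the
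elements of $S$.

Every non-zero vector has an admissible difference, so $S\subset S_{a,b}$. If a sum lies outside a
line through the origin then so does one of its terms, so it is enough to take the admissible
differences of generators of $S$. Clearly $S\subset T$ implies $S_{a,b}\subset T_{a,b}$. When $S$ is
finitely generated, (\ref{e. monomials}) gives
\begin{equation}\label{e. toric chart}
N_{(\chi^a,\chi^b)}(\C[S])=\C[S_{a,b}].
\end{equation}
This is the known description of the Nash blowup of a toric surface (see \cite{GS1}, \cite{GT},
\cite{GM}).

From now on $a=(2,0)$. The number of generators may grow under $S\mapsto S_{a,b}$. The next
definition allows us to follow only three of them besides $a$.

\begin{defi}
Let $b\in\Z^2\setminus\Q a$ and $p,q\in\Z^2$. Let
$$T(b;p,q)=\langle a,\ b,\ p+k(b-a),\ q+k(b-a)\mid k\geq0\rangle.$$
A semigroup $S$ has \textit{type} $(b;p,q)$ if $\{a,b,p,q\}\subset S\subset T(b;p,q)$. The order of
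$p$ and $q$ is irrelevant. For $m\neq0$ we also define
$$\rho_b(m)=\begin{cases}m-a&\mbox{if }m\in\Q a,\\ m-b&\mbox{if }m\notin\Q a.\end{cases}$$
\end{defi}

\begin{lem}\label{l. rules}
Suppose that $S$ has type $(b;p,q)$, with $p,q\neq0$.
\begin{itemize}
\item[(i)] $S_{a,b}$ has type $(b;\rho_b(p),\rho_b(q))$.
\item[(ii)] If $p\notin\Q a$, then $S_{a,p}$ has type $(p;b-p,\rho_p(q))$.
\end{itemize}
\end{lem}
\begin{proof}
In both cases the new vectors are admissible differences, which gives the first inclusion. For the
second one we examine the generators of $T(b;p,q)$. Let $\delta=b-a$. The two vectors defining the
chart have $0$ as their only admissible difference.

(i) Consider the generator $m=p+k\delta$; the argument for $q$ is the same. If $p\notin\Q a$, then
$m-b=\rho_b(p)+k\delta$ and $m-a=\rho_b(p)+(k+1)\delta$. If $p\in\Q a$, then
$m-a=\rho_b(p)+k\delta$ and $m-b=\rho_b(p)+(k-1)\delta$, and the latter is not admissible for $k=0$.
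So every admissible difference lies in $T(b;\rho_b(p),\rho_b(q))$.

(ii) Let $T'=T(p;b-p,\rho_p(q))$. Let $I\subset T'$ be the set of sums of generators of $T'$ having
at least one term of the form $(b-p)+k(p-a)$ or $\rho_p(q)+k(p-a)$. This set is stable under adding
elements of $T'$ and under adding $p-a$. In particular $\delta=(b-p)+(p-a)\in I$, and $m-p\in I$
implies $m-a\in I$. Now $b-p\in I$, and the following vectors also lie in $I$:
\begin{align*}
(p+k\delta)-p&=k\delta &&(k\geq1),\\
(q+k\delta)-p&=\rho_p(q)+k\delta &&(k\geq0,\ q\notin\Q a),\\
(q+k\delta)-p&=\rho_p(q)+(b-p)+(k-1)\delta &&(k\geq1,\ q\in\Q a).
\end{align*}
The only generator left is $q$ when $q\in\Q a$. Its only admissible difference is $\rho_p(q)$.
\end{proof}

\subsection{A toric surface of period 29}

Consider the semigroups
\begin{align*}
\Gamma&=\langle(2,0),\ (615,38),\ (779,48),\ (1477,91)\rangle,\\
\Gamma'&=\langle(1488,-86),\ (-1366,79),\ (-120,7),\ (-119,7)\rangle.
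\end{align*}
We denote the generators of $\Gamma'$ by $c_1,c_2,c_3,c_4$, in this order. They generate the group
$\Z^2$, since $c_4-c_3=(1,0)$ and $\gcd(7,79)=1$. The matrix
$$\begin{pmatrix}698&12077\\43&744\end{pmatrix}$$
has determinant $1$ and sends the generators of $\Gamma'$ to those of $\Gamma$. Thus
$\Gamma\cong\Gamma'$.

We define semigroups $S_0=\Gamma,S_1,\ldots,S_{28}$ by $S_n=(S_{n-1})_{a,b}$, where the vector $b$
used at step $n$ is given by the following table.
$$
\begin{array}{c|c|c|c}
\mbox{steps}&b&p&q\\ \hline
1&(615,38)&(164,10)&(862,53)\\
2\mbox{--}4&(164,10)&(123,8)&(370,23)\\
5&(123,8)&(41,2)&(247,15)\\
6\mbox{--}8&(41,2)&(0,2)&(124,9)\\
9&(0,2)&(124,7)&(41,0)\\ \hline
10\mbox{--}16&(0,2)&(124,-7)&(27,0)\\
17\mbox{--}27&(124,-7)&(-1364,79)&(5,0)\\
28&(-1364,79)&(1488,-86)&(3,0)
\end{array}
$$
At step 29 we use the pair formed by $c_1$ and $c_1+c_2=(122,-7)$, that is,
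$S_{29}=(S_{28})_{c_1,\,c_1+c_2}$. These vectors are independent because $\det(c_1,c_2)=76$.

\begin{pro}\label{p. period}
The two vectors used at step $n$ belong to $S_{n-1}$, so the sequence is well defined. After the
last step of each row of the table, the semigroup has type $(b;p,q)$. Moreover, $S_{29}=\Gamma'$.
\end{pro}
\begin{proof}
$S_0$ has type $((615,38);(779,48),(1477,91))$. The table is obtained by applying (ii) of lemma
\ref{l. rules} at steps $2,5,6,9,17,28$, and (i) at the remaining steps. After step 9 we have
exchanged $p$ and $q$. From then on $q\in\Q a$, so each step subtracts $a$ from $q$.

Next we check that $c_1+c_2$ and $c_1+2c_2$ belong to $S_{28}$. After step 26 we have
$p=(-1240,72)\notin\Q(124,-7)$, so $(-1242,72)\in S_{27}$. Neither $(124,-7)$ nor $(-1242,72)$ lies
in $\Q(-1364,79)$. Subtracting $a$ at step 28, we get
$$c_1+c_2=(122,-7)\in S_{28},\qquad c_1+2c_2=(-1244,72)\in S_{28}.$$
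The vectors $c_1+2c_2$, $a$ and $(3,0)$ of $S_{28}$ lie outside $\Q c_1$. Subtracting $c_1+c_2$ from
them gives $c_2$, $c_3$ and $c_4$. Hence $\Gamma'\subset S_{29}$.

In the last row of the table $b-a=c_2$ and $p=c_1$. So $S_{28}$ is contained in the semigroup
generated by
$$a+kc_2,\qquad(3,0)+kc_2,\qquad c_1+kc_2\qquad(k\geq0).$$
Subtracting $c_1$ or $c_1+c_2$ from one of these gives $c_3+lc_2$, $c_4+lc_2$ or $lc_2$ with
$l\geq0$. The only exception is $c_1-(c_1+c_2)$, which is not admissible. Hence
$S_{29}\subset\Gamma'$.
\end{proof}

Since $\Gamma\subset\Z_{\geq0}^2$, neither $\Gamma$ nor $\Gamma'$ has a non-zero invertible element.
The corresponding toric surfaces therefore have an \textit{origin}, the point where all non-constant
monomials vanish.

\begin{coro}\label{c. toric}
The origin of $Y=\Spec\C[\Gamma']$ is persistent.
\end{coro}
\begin{proof}
We have $(2,0)\in\Gamma$ and $(1,0)\notin\Gamma$, so $Y\cong\Spec\C[\Gamma]$ is not normal. Its
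singular locus is non-empty, closed and invariant under the torus, so it contains the origin. By
lemma \ref{l. chart}, (\ref{e. toric chart}) and proposition \ref{p. period}, $\Spec\C[\Gamma']$ is
open in the 29th Nash blowup of $\Spec\C[\Gamma]$, and its origin lies over the origin. Repeating
this, $Y^{(29k)}$ has a singular point over the origin for every $k$. The same then holds for every
$Y^{(n)}$.
\end{proof}

\subsection{Hypersurfaces leading to the toric surface}

We now enter the cycle after step 9. The two monomials $\chi^p$ and $\chi^q$ of that row can be
replaced by their sum, because derivatives separate them. Let
$$x=u^2,\qquad y=v^2,\qquad z_0=u^{41}+u^{124}v^7,\qquad R_0=\C[x,y,z_0].$$
For $1\leq j\leq20$, let $R_j=N_f(R_{j-1})$, where $f$ is the pair of monomials whose exponents are
used at step $9+j$.

\begin{pro}\label{p. surface}
Each of these pairs belongs to $R_{j-1}$, and $R_{20}=\C[\Gamma']$.
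\end{pro}
\begin{proof}
The first pair is $(x,y)$, and $R_1$ contains $\partial z_0/\partial y=\frac72\chi^{(124,5)}$. Here
$(124,5)$ is the vector $p$ after step 10. In the proof of proposition \ref{p. period}, the vectors
used at steps $11,\ldots,29$, as well as $c_1$, $c_2$ and $c_3$, were obtained from $a$, $(0,2)$ and
$(124,5)$ by admissible differences, without using the column $q$. By (\ref{e. monomials}), the
corresponding monomials appear in the rings $R_j$ at the same stages. So the sequence is well defined
and $\chi^{c_1},\chi^{c_2},\chi^{c_3}\in R_{20}$.

Apply to $z_0$ the derivations $\partial/\partial\chi^a$ of steps $10,\ldots,28$ in turn, and then
the derivation $\partial/\partial\chi^{c_1+c_2}$ of step 29. By (\ref{e. monomials}) the result is
$$\lambda\chi^{c_4}+\mu\chi^{(-36,14)}\in R_{20},\qquad\lambda,\mu\in\Q,\quad\lambda\neq0.$$
Since $(-36,14)=2c_3+102a$, it follows that $\chi^{c_4}\in R_{20}$. Thus $\C[\Gamma']\subset R_{20}$.
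Conversely $R_0\subset\C[S_9]$, so (\ref{e. toric chart}) gives $R_j\subset\C[S_{9+j}]$ for all $j$.
\end{proof}

In higher dimensions we combine this surface with example \ref{e. first}. Let $d\geq2$, take new
variables $s=(s_1,\ldots,s_{d-2})$, and put
$$t_i=xs_i^2,\qquad z=z_0+x^2\sum_is_i^3,\qquad A_0=\C[x,y,t_1,\ldots,t_{d-2},z].$$
Define $A_1=N_{(x,y,t)}(A_0)$ and $A_2=N_{(x,y,xs_1,\ldots,xs_{d-2})}(A_1)$. For $3\leq j\leq20$
define $A_j=N_{(f,s)}(A_{j-1})$, where $f$ is the pair used for $R_j$. When $d=2$ we have $A_j=R_j$.

\begin{coro}\label{c. all d}
The rings $A_j$ are well defined, and $A_{20}=\C[\Gamma'][s]$ is the coordinate ring of
$Y\times\C^{d-2}$.
\end{coro}
\begin{proof}
Let $\partial_x,\partial_y,\partial_{s_i}$ be the derivations for the variables $(x,y,s)$. As in
example \ref{e. first}, $A_1$ is obtained from $A_0$ by adjoining
$$xs_i,\qquad\partial_yz_0,\qquad\partial_xz_0+\frac12x\sum_is_i^3.$$
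The derivations defining $A_2$ are $\partial_x-x^{-1}\sum_is_i\partial_{s_i}$, $\partial_y$ and
$x^{-1}\partial_{s_i}$. They map $x\C[x,s]$ into $\C[x,s]$, and they act on $\C(u,v)$ as
$\partial_x$, $\partial_y$ and $0$. Moreover $x^{-1}\partial_{s_i}(t_i)=2s_i$. Therefore $A_2$ is
generated by $x$, $y$, $s$ and the derivatives of $z_0$ of order at most two, that is, $A_2=R_2[s]$.
It follows that $A_j=R_j[s]$ for all $j\geq2$.
\end{proof}


\section{Approximation by isolated singularities}

Throughout this section $(W,w)$ is a reduced irreducible germ of dimension $d$, with analytic local
ring $(\Ox,\m)$, and $\ep\in\m$ is non-zero. We consider a map from $W$ to a hypersurface that
contracts $\{\ep=0\}$ to the origin. Adding high powers of the coordinates to the equation makes the
singularity isolated, a device familiar from the work of I. Iomdin \cite{Io}. We show that this
changes the map very little. Part (i) below is a case of J.-C. Tougeron's implicit function theorem
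(see \cite{To}).

\begin{lem}\label{l. approximation}
Let $x_1,\ldots,x_d,z\in\ep\Ox$, where $\mathbf x=(x_1,\ldots,x_d)$ is algebraically independent.
Let $F\in\C[X_1,\ldots,X_d,T]$ be such that $F(\mathbf x,z)=0$ and the derivative $F_T(\mathbf x,z)$
divides $\ep^L$ in $\Ox$. Let $M\geq2L+2$.
\begin{itemize}
\item[(i)] Let $G$ be a polynomial all of whose monomials have degree at least $M$. There exists
$\tilde z\in z+\ep^{M-L}\Ox$ such that $\C[\mathbf x,\tilde z]$ is the coordinate ring of an
irreducible component of $\V(F+G)\subset\C^{d+1}$ through the origin.
\item[(ii)] $G$ can be chosen so that this component is non-singular outside the origin.
\end{itemize}
\end{lem}
\begin{proof}
(i) Let $H=F+G$, $h=H(\mathbf x,z)$ and $D=H_T(\mathbf x,z)$. Then $h\in\ep^M\Ox$. Since
$G_T(\mathbf x,z)\in\ep^{M-1}\Ox$, the element $D$ is a unit times $F_T(\mathbf x,z)$, so it divides
$\ep^L$. In particular $h/D^2\in\m$. Taylor's formula gives
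$$H(\mathbf x,z+D\eta)=D^2\big(h/D^2+\eta+\eta^2Q(\eta)\big),\qquad Q\in\Ox[\eta].$$
By Hensel's lemma the last factor has a root $\eta\in\m$, and the equation shows that $\eta$ is a
unit times $h/D^2$. Let $\tilde z=z+D\eta$. Then $\tilde z-z\in\ep^{M-L}\Ox$ and
$H(\mathbf x,\tilde z)=0$. The polynomial $H$ is non-zero because $D\neq0$. So the domain
$\C[\mathbf x,\tilde z]$ has dimension $d$ and corresponds to a component of $\V(H)$. This component
contains the origin because $\mathbf x$ and $\tilde z$ vanish at $w$.

(ii) The linear system spanned by $F,X_1^M,\ldots,X_d^M,T^M$ has no base points outside the origin.
By Bertini's theorem, its general member is non-singular outside the origin.
\end{proof}

Next we follow such an approximation through a sequence of charts. Assume that we are given
$\C$-derivations $\theta_1,\ldots,\theta_d$ of $\Ox$ with $\theta_i(\ep)\in\ep\Ox$. They preserve
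every ideal $\ep^n\Ox$. For $f=(f_1,\ldots,f_d)$ we write $[f]=\det(\theta_if_j)$.

\begin{pro}\label{p. stability}
Let $B_0=\C[\mathbf x,z]\subset B_1\subset\cdots\subset B_k\subset\Ox$ be domains of dimension $d$,
with $B_j=N_{f^{(j)}}(B_{j-1})$. Assume that $(W,w)$ is the germ of $\Spec B_k$ at a point, and that
each $[f^{(j)}]$ divides $\ep^K$. Let $\tilde z\in z+\ep^{kK+2}\Ox$ be such that
$X=\Spec\C[\mathbf x,\tilde z]$ has dimension $d$. Then the map
$(\mathbf x,\tilde z):(W,w)\to X$ lifts to a closed embedding of $(W,w)$ into a germ of $X^{(k)}$.
\end{pro}
\begin{proof}
Let $n_j=(k-j)K+2$. We construct by induction generators $g_1,\ldots,g_r$ of $B_j$ and elements
$\tilde g_l\in g_l+\ep^{n_j}\Ox$ such that $\tilde B_j=\C[\tilde g_1,\ldots,\tilde g_r]$ is the
coordinate ring of an open subset of $X^{(j)}$. For $j=0$ we take $(\mathbf x,z)$ and
$(\mathbf x,\tilde z)$.

Suppose this is done for $j-1$, and write $f=f^{(j)}$. Express each $f_i$ as a polynomial in the
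$g_l$, and let $\tilde f_i$ be the same polynomial in the $\tilde g_l$. Determinants formed with and
without tildes are congruent modulo $\ep^{n_{j-1}}\Ox\subset[f]\,\ep^{n_j}\Ox$. Using Cramer's rule,
we get
$$[\tilde f]\in[f]\,(1+\ep^{n_j}\Ox),\qquad
[\tilde f_1,\ldots,\tilde g_l,\ldots,\tilde f_d]\in[f]\Big(\frac{\partial g_l}{\partial f_i}
+\ep^{n_j}\Ox\Big),$$
where $\tilde g_l$ replaces $\tilde f_i$. In particular $[\tilde f]\neq0$, so $\tilde f$ is
algebraically independent. The quotient of the second determinant by the first is
$\partial\tilde g_l/\partial\tilde f_i$. Since $\partial g_l/\partial f_i\in B_j\subset\Ox$, we obtain
$$\frac{\partial\tilde g_l}{\partial\tilde f_i}\in\frac{\partial g_l}{\partial f_i}+\ep^{n_j}\Ox.$$
We add these derivatives to the two lists. Then $\tilde B_j=N_{\tilde f}(\tilde B_{j-1})$, and lemma
\ref{l. chart} completes the induction.

For $j=k$, the elements $g_l-g_l(w)$ generate $\m$, and $\tilde g_l-g_l\in\m^2$. Hence the elements
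$\tilde g_l-\tilde g_l(w)$ also generate $\m$. This means that the $\tilde g_l$ define a closed
embedding of $(W,w)$ into a germ of $\Spec\tilde B_k$.
\end{proof}


\section{Counterexamples with isolated singularities}

We can now prove our two theorems. The first one uses the period found in Section 2. The second one
only requires lemmas \ref{l. chart} and \ref{l. approximation}.

\subsection{Nash blowups}

To obtain an explicit equation we need two divisibility estimates.

\begin{lem}\label{l. divisibility}
The following hold in $\C[\Gamma']$.
\begin{itemize}
\item[(i)] If $m$ is the sum of the two vectors used at one of the steps $10,\ldots,29$, then
$\chi^m$ divides $x^{100}$.
\item[(ii)] $\chi^{(206,7)}$ divides $x^{250}$.
\end{itemize}
\end{lem}
\begin{proof}
Let $\alpha(i,j)=43i+744j$ and $\beta(i,j)=79i+1366j$. The values of $(\alpha,\beta)$ on
$c_1,c_2,c_3,c_4$ and $a$ are
$$(0,76),\quad(38,0),\quad(48,82),\quad(91,161),\quad(86,158).$$
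The group $\Z^2/(\Z c_1+\Z c_2)$ has order $76$ and is generated by $c_3$ and $c_4$. So each class is
represented by a sum of at most $75$ terms equal to $c_3$ or $c_4$. An element of $\Z c_1+\Z c_2$
with $\alpha,\beta\geq0$ lies in $\langle c_1,c_2\rangle$. Therefore $\Gamma'$ contains every vector
with
$$\alpha\geq75\cdot91=6825\quad\mbox{and}\quad\beta\geq75\cdot161=12075.$$
In (i), $m$ is $(2,2)$, $(126,-7)$, $(-1362,79)$ or $2c_1+c_2$. In all cases $\alpha(m)\leq1574$ and
$\beta(m)\leq2890$, so $100a-m\in\Gamma'$. For $m=(206,7)=c_3+163a$ we have $\alpha(m)=14066$ and
$\beta(m)=25836$, so $250a-m\in\Gamma'$.
\end{proof}

\begin{teo}\label{t. main}
For every $d\geq2$ there is a hypersurface $X\subset\C^{d+1}$ with an isolated singularity at the
origin such that, for all $n$, the $n$-th iterated Nash blowup $X^{(n)}$ has a singular point over
the origin. For $d=2$ one can take
\begin{equation}\label{e. surface}
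(z^2-x^{41}-x^{124}y^7)^2-4x^{165}y^7+x^{2500}+y^{2500}=0.
\end{equation}
\end{teo}
\begin{proof}
We use the rings of corollary \ref{c. all d}. Let $W=\Spec A_{20}=Y\times\C^{d-2}$, and let $w$ be the
point given by the origin of $Y$ and $s=(1,\ldots,1)$. The germ $(W,w)$ is irreducible, because the
normalization of $Y$ has only one point over the origin. The point $w$ is persistent by corollary
\ref{c. toric} and (ii) of lemma \ref{l. persistent}.

We take $\ep=x$. We have $(3,0),(124,-7)\in S_{28}\subset\Gamma'$, and
$(-2,2)=c_2+11(124,-7)$. Together with $a,c_3,c_4\in\Gamma'$, this shows that $\m$ contains
$$y/x,\qquad u^{37},\qquad u^{120}v^7,\qquad u^{83}v^7.$$
In particular $x,y,t_i,z\in\ep\Ox$.

Write $z=z_1+\cdots+z_d$, where $z_1=u^{41}$, $z_2=u^{124}v^7$ and $z_{i+2}=x^2s_i^3$. The product
over all choices of signs
$$F=\prod(T\pm z_1\pm\cdots\pm z_d)$$
is a polynomial in $T$ and in the squares $x^{41}$, $x^{124}y^7$, $xt_i^3$ of the $z_j$. It vanishes
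at $T=z$, and its derivative there is
$$\prod_{\emptyset\neq J\subset\{1,\ldots,d\}}\Big(2\sum_{j\in J}z_j\Big).$$
If $J\not\subset\{1,2\}$, the corresponding factor is $x^2$ times a unit of $\Ox$. The product of the
other three factors is $8\chi^{(206,7)}(1+u^{83}v^7)$. By lemma \ref{l. divisibility}, the derivative
divides $\ep^L$, where $L=250+2(2^d-4)$.

As derivations $\theta_i$ we take $u\,\partial/\partial u$, $v\,\partial/\partial v$ and the
$\partial/\partial s_i$. They preserve $A_{20}$, so they extend to $\Ox$, and they map $\ep$ into
$\ep\Ox$. Let $f^{(j)}$ be the tuple defining $A_j$. Up to a unit, $[f^{(j)}]$ equals
$x^{d-2}\chi^{(2,2)}$ for $j=1,2$, and it is one of the monomials in (i) of lemma
\ref{l. divisibility} for $j\geq3$. Hence it divides $\ep^K$, where $K=98+d$.

Let $M\geq\max\{2L+2,\ L+20K+2\}$. For any $G$ as in (i) of lemma \ref{l. approximation} we obtain
$\tilde z\in z+\ep^{20K+2}\Ox$ and a component $X$ of $\V(F+G)$ through the origin. By proposition
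\ref{p. stability}, $(W,w)$ embeds into $X^{(20)}$ at a point over the origin. By (iii) and (i) of
lemma \ref{l. persistent}, the origin is a persistent point of $X$. Choosing $G$ as in (ii) of lemma
\ref{l. approximation} proves the first statement.

For $d=2$ we have $L=250$ and $K=100$, so $M=2500$ is allowed. With $G=x^M+y^M$, and writing $z$ for
the variable $T$, the equation $F+G=0$ is (\ref{e. surface}). It remains to see that its singularity
at the origin is isolated. At a singular point $z(z^2-x^{41}-x^{124}y^7)=0$. According to which factor
vanishes, $(x,y)$ is a singular point of one of the curves
$$x^{82}\big((1-x^{83}y^7)^2+x^{M-82}\big)+y^M=0,\qquad g:=x^M+y^M-4x^{165}y^7=0.$$
Near the origin the first one is analytically equivalent to $x^{82}+y^M=0$, whose singularity is
isolated. For the second one, $Mg-xg_x-yg_y=4(172-M)x^{165}y^7$, so $g=g_x=g_y=0$ implies $x=y=0$.
Finally, $x=y=0$ implies $z=0$ on the surface.
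\end{proof}

\subsection{Normalized Nash blowups}

The next theorem is a form of ``Murphy's law'', in the sense of R. Vakil \cite{Va}. The proof uses the
classical Legendre transformation: we first prescribe the slopes of the tangent hyperplanes and then
recover the hypersurface from them.

\begin{teo}\label{t. universal}
Let $Z$ be a normal variety of dimension $e\geq1$, let $o\in Z$, and let $d\geq2e+1$. There is an
irreducible hypersurface $X\subset\C^{d+1}$, non-singular outside the origin, whose normalized Nash
blowup has a germ isomorphic to $(Z,o)\times(\C^{d-e},0)$ at some point over the origin.
\end{teo}
\begin{proof}
We may assume that $Z$ is affine. Choose a finite map $p=(p_1,\ldots,p_e):Z\to\C^e$ with $p(o)=0$, and
$\zeta\in\C[Z]$ generating $\C(Z)$ over $\C(p)$. Let $P\in\C[p][T]$ be the monic minimal polynomial of
$\zeta$, and let $k$ be its degree. Let $\ep\in\C[p]$ be $p_1$ times the discriminant of $P$. Over
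$\{\ep\neq0\}$, the map $p$ is \'etale and $(p,\zeta)$ identifies $Z$ with $\V(P)$.

Let $W=Z\times\C^{d-e}$, with coordinates $s$, $\sigma_1,\ldots,\sigma_e$,
$\tau_1,\ldots,\tau_{d-2e-1}$ on the second factor. Let $w$ be the point over $o$ where $s=1$ and
$\sigma=\tau=0$, and let $\Ox$ be its analytic local ring. The map
$\xi=(p,s,\sigma,\tau):W\to\C^d$ is finite, and $\ell=s+\sum\sigma_ip_i$ is a unit of $\Ox$. Define
$$Q=\frac12\ep^2\Big(\ell^2+\sum_j\tau_j^2\Big),\qquad x_i=\frac{\partial Q}{\partial\xi_i},\qquad
h=\sum_{i=1}^d\xi_ix_i-Q.$$
Then $x_i,h\in\ep\,\C[\xi]$ and $dh=\sum\xi_i\,dx_i$. Indexing each $x_i$ by its variable, we have
$$x_s=\ep^2\ell,\quad x_{\sigma_i}=p_ix_s,\quad x_{\tau_j}=\ep^2\tau_j,\quad
x_{p_i}=\sigma_ix_s+\ep\,\frac{\partial\ep}{\partial p_i}\Big(\ell^2+\sum_j\tau_j^2\Big).$$
Where $\ep\ell\neq0$, these equations can be solved in turn for $p$, $\ell$, $\tau$, $\sigma$ and $s$.
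More precisely, let $\Delta=x_s^{1+\deg\ep}\,\ep(x_\sigma/x_s)\in\C[\mathbf x]$. Then $\Delta$ is a
unit times a power of $\ep$ in $\Ox$, and
\begin{equation}\label{e. inverse}
\C[\mathbf x,\Delta^{-1}]=\C[\xi,(\ep\ell)^{-1}].
\end{equation}
Thus $\mathbf x:W\to\C^d$ is \'etale on $\{\ep\ell\neq0\}$. So there is $r\geq0$ such that the vector
fields $\ep^r\partial/\partial x_i$ preserve $\Ox$. With $n=r+2$, each $\partial/\partial x_i$ maps
$\ep^n\Ox$ into $\ep\Ox$. Put
$$z=h+\ep^n\zeta,\qquad F=\Delta^N\ep^{nk}P\big(p,(T-h)/\ep^n\big).$$
By (\ref{e. inverse}), $F\in\C[\mathbf x,T]$ for large $N$. We have $F(\mathbf x,z)=0$, and
$F_T(\mathbf x,z)=\Delta^N\ep^{n(k-1)}P_T(p,\zeta)$ divides a power of $\ep$ in $\Ox$. Lemma
\ref{l. approximation} gives $\tilde z\in z+\ep^{n+2}\Ox$ such that the hypersurface
$X=\Spec\C[\mathbf x,\tilde z]$ is non-singular outside the origin. Since
$\tilde z-h\in\ep^n\Ox$, we have
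\begin{equation}\label{e. slopes}
\frac{\partial\tilde z}{\partial x_i}\in\xi_i+\ep\Ox.
\end{equation}
By lemma \ref{l. chart}, the functions $\mathbf x$, $\tilde z$ and $\partial\tilde z/\partial x_i$
define a holomorphic map $\Phi:(W,w)\to X^{(1)}$, and $\Phi(w)$ lies over the origin.

The germ $\Phi$ is finite. Indeed, on its fiber through $w$ we have $x_s=0$, hence $\ep=0$, and then
$\xi=\xi(w)$ by (\ref{e. slopes}).

We claim that $\Phi$ is injective on $\{\ep\neq0\}$ near $w$. Two distinct points $w',w''$ of this
set with the same $\mathbf x$ have the same $\xi$, by (\ref{e. inverse}). So $\zeta(w')$ and
$\zeta(w'')$ are distinct roots of the same polynomial $P(p,T)$. Its roots are bounded near $p=0$, so
the formula for the discriminant gives $|\zeta(w')-\zeta(w'')|\geq C_1|\ep|$ for a constant $C_1>0$.
Consequently, for another constant $C_2$,
$$|\tilde z(w')-\tilde z(w'')|\geq C_1|\ep|^{n+1}-C_2|\ep|^{n+2}>0$$
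in a small neighborhood of $w$. This proves the claim.

Therefore $\Phi$ is finite and generically injective, and its image is an irreducible component of
the germ of $X^{(1)}$ at $\Phi(w)$. Since $(W,w)$ is normal, it is the normalization of this
component. Hence it is a germ of the normalization of $X^{(1)}$.
\end{proof}

We apply this to the following result of Castillo, Duarte, Leyton-\'Alvarez and Liendo.

\begin{teo}\label{t. CDLL}
There is a normal affine complex variety of dimension four all of whose iterated normalized Nash
blowups are singular.
\end{teo}
\begin{proof}
This is contained in the main theorem of \cite{CDLL1}.
\end{proof}

\begin{coro}
For every $d\geq9$ there is a hypersurface in $\C^{d+1}$, with a single singular point, all of whose
iterated normalized Nash blowups are singular.
\end{coro}
\begin{proof}
Let $Z$ be as in theorem \ref{t. CDLL}. The images in $Z$ of the singular loci of its iterated
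normalized Nash blowups form a decreasing sequence of non-empty Zariski closed sets. So they have a
common point $o$. Apply theorem \ref{t. universal} to $(Z,o)$. The conclusion follows because the
normalized Nash blowup is local in the analytic topology and commutes with taking the product with
$\C^{d-4}$.
\end{proof}

\begin{rem}
The corollary is false for $d=2$ by \cite{Sp}. We make no claim about the normalized question for
$3\leq d\leq8$.
\end{rem}

\end{document}
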